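\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thm-defi}[thm]{Theorem-Definition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
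\newcommand{\cZ}{\mathcal Z}
\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bH}{\mathbb H}
\newcommand{\bL}{\mathbb L}\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bT}{\mathbb T}\newcommand{\bV}{\mathbb V}\newcommand{\bZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}\newcommand{\fr}{\mathfrak r}\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sE}{\mathsf E}\newcommand{\sH}{\mathsf H}
\newcommand{\tM}{\widetilde{\cM}}\newcommand{\tX}{\widetilde{\cX}}\newcommand{\hX}{\widehat{\cX}}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\red}{\mathrm{red}}
\newcommand{\Ohat}{\widehat{\cO}^{\vir}}
\newcommand{\Ob}{\mathcal Ob}\newcommand{\IC}{\mathrm{IC}}
\newcommand{\pH}{{}^{\mathrm p}\cH}
\newcommand{\git}{/\!\!/}\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\DR}{DR}\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Crit}{Crit}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Hom}{Hom}
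\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

\title[Integral DT Invariants via Kirwan Blowups]{Integral Donaldson-Thomas Invariants via Kirwan Blowups and Intersection Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kiem, Li and Savvas count semistable sheaves on a Calabi-Yau threefold by a virtual cycle on a Deligne-Mumford stack $\tM$, obtained from the moduli stack $\cM$ by Kirwan blowups. Their count is a rational number.

We show that a natural twist of the virtual structure sheaf of $\tM$ pushes forward to an integral zero-cycle on the good moduli space, whose degree is the Euler characteristic of a canonical perverse sheaf. This gives an integral, deformation invariant and categorified count, with no genericity assumption on the polarization. The index formula holds for every oriented $(-1)$-shifted symplectic stack with affine diagonal and a proper good moduli space. It rests on a Dolbeault theorem for the intersection cohomology of GIT quotients.
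\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and results}
Let $W$ be a smooth projective Calabi-Yau threefold. If all semistable sheaves of Chern character $\gamma$ on $W$ are stable, the Donaldson-Thomas (DT) invariant of class $\gamma$ has three descriptions. It is the degree of an integral virtual cycle \cite{Tho00}, and hence deformation invariant. It is a weighted Euler characteristic of the moduli space \cite{Beh09}. It is also the Euler characteristic of the hypercohomology of a perverse sheaf \cite{BBDJS15,KL12}.

In the presence of strictly semistable sheaves, these descriptions have been generalized separately. Joyce-Song \cite{JS12} extend the second. BPS sheaves \cite{DM20,BDIKP25} extend the third when the polarization is generic. The first is extended by the main theorem of Kiem-Li-Savvas \cite{KLS24}: Kirwan blowups turn the moduli stack $\cM$ into a proper Deligne-Mumford (DM) stack $\tM$ with a zero-dimensional virtual cycle, whose degree is a deformation invariant rational number. Savvas \cite{Sav23} removed the assumption that $\cM$ is a GIT quotient, Kiem-Savvas \cite{KS21} constructed a virtual structure sheaf $\cO^\vir_{\tM}$, and Hekking-Rydh-Savvas \cite{HRS22} gave a derived construction of $\tM$. These works provide neither a Behrend formula nor a categorification. In fact, for a general d-critical stack $\deg[\tM]^\vir$ is not an integer (Example~\ref{example}), so it cannot be the Euler characteristic of a complex of vector spaces.

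We recover all three descriptions from the same stack $\tM$ and the same obstruction theory. Let $\cM$ be a stack of DT type (Definition~\ref{DTtype}), with proper good moduli space $M$ and an orientation $K_\cM^{1/2}$. Let $\pi\colon\tM\to M$ be the natural map, and let $E_d$ be the exceptional divisor of the step that removes the stabilizers of dimension $d$. Put
\begin{equation}\label{twist}
\Ohat_{\tM}=\cO^\vir_{\tM}\otimes K_\cM^{1/2}\Bigl(\sum_{d\geq1}d\,E_d\Bigr)\in K_0(\tM).
\end{equation}

\begin{thm}[Theorems~\ref{perverse} and \ref{index}]\label{A}
Let $\cM$ be an oriented stack of DT type.
\begin{enumerate}
\item There is a canonical perverse sheaf $\cP_M$ on $M$ with the following local form. Wherever $\cM$ is the critical locus of a function $f$ on a smooth stack $[S/G]$, it consists of the vanishing cycles of $f$ with coefficients in the intersection complex of $S\git G$. Here the intersection complex is twisted by the orientation, and is taken to be zero if $S$ has no stable points.
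\item The class $\pi_*\Ohat_{\tM}\in K_0(M)$ is represented by a zero-cycle with integer coefficients. If $\nu\colon M\to\bZ$ is the pointwise Euler characteristic of $\cP_M$, then
$$\chi\bigl(\tM,\Ohat_{\tM}\bigr)=\chi(M,\nu)=\sum_i(-1)^i\dim\bH^i(M,\cP_M).$$
\end{enumerate}
\end{thm}

The stabilizers of closed points may be arbitrary reductive groups, the tangent spaces need not be symmetric, and $M$ need not be projective. At a stable point with trivial stabilizer, $\nu$ is the Behrend function.

\begin{thm}[Theorem-Definition~\ref{IDT} and Theorem~\ref{definv}]\label{B}
Let $\cM$ be the rigidified stack of Gieseker semistable sheaves of Chern character $\gamma$ on $W$, for any polarization, or a stack of Bridgeland semistable complexes as in \cite{Sav23}. The integer $\mathrm{IDT}_\gamma(W)$ computed in Theorem~\ref{A} does not depend on the orientation and is unchanged under deformations of $W$.
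\end{thm}

For a generic polarization $\cP_M$ is the BPS sheaf (Remark~\ref{BPS}), so $\mathrm{IDT}_\gamma(W)$ is then the Euler characteristic of BPS cohomology.

The main step concerns smooth stacks. If $\cX$ is smooth, the obstruction sheaf of \cite{KLS24} is a vector bundle $F$ on Kirwan's partial desingularization $\tX$. Let $L=\cO(\sum c_EE)$, where $E$ runs over the components of the exceptional divisors and $c_E$ is the codimension of the corresponding center in the GIT quotient.

\begin{thm}[Theorem~\ref{dolbeault}]\label{C}
Let $X$ be a GIT quotient of a connected smooth projective variety by a reductive group, with nonempty stable locus, and let $\cX$ be the quotient stack of the semistable locus. For all $p,q$,
$$IH^{p,q}(X)\cong H^q\bigl(\tX,\wedge^pF\otimes L\bigr).$$
\end{thm}

\subsection{Sketch of the proof}
Consider a quotient $X=N\git R$ of dimension $c$, where $R$ is connected and $N$ is a representation without invariant vectors. It is a cone, so its cohomology groups are graded. A local calculation shows that the cohomology of $\wedge^pF\otimes L$ is the part of weight $\geq2p-c$ of its cohomology over the punctured cone. On the other hand, we prove that the $p$-th Hodge piece of $\IC_X$ has cohomology only in weights $>2p-c$. By duality, its local cohomology at the vertex has weights $<2p-c$. So both sides are obtained from the punctured cone by the same truncation. Induction along Kirwan's algorithm then gives an equivariant form of Theorem~\ref{C}.

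For singular $\cM$, differentials of functions on $M$ define a map from $\pi^*\Omega_M$ to the obstruction sheaf. It transports the obstruction cone to a $K$-theory class on $\Omega_M$ with Lagrangian support. Theorem~\ref{C} for cones identifies the cycle of this class with the characteristic cycle of $\cP_M$. Finally, over an algebraic space, the restriction of such a class to the zero section depends only on its cycle.

\subsection{Related results}
The virtual canonical bundle of $\tM$ is locally $K_\cM(\sum(2d-1)E_d)$. Thus \eqref{twist} is the square root twist of Nekrasov-Okounkov \cite{NO16}, with the half-integers rounded up. The use of a Lagrangian cycle follows Behrend \cite{Beh09}.

The link between DT invariants and intersection cohomology is due to Meinhardt-Reineke \cite{MR19}. Vanishing cycles of intersection complexes were used as BPS sheaves by Davison-Meinhardt \cite{DM20}. Our definition of $\cP_M$ is modelled on \cite{BDIKP25}, where the BPS sheaf of a symmetric stack is complementary to the image of Hall induction.

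Kirwan \cite{Kir86} computes the intersection Betti numbers of $X$ from those of $\tX$ by subtracting a correction for each blowup. Lemma~\ref{ICside} is a Hodge module form of her formula, and Theorem~\ref{C} says that replacing $\Omega^p_{\tX}$ by $\wedge^pF\otimes L$ performs all these subtractions. In Section~\ref{weights} we use the flag variety device and the equivariant de Rham complexes of Teleman \cite{Tel00}, together with approximation by proper maps as in \cite{DM20,Kin24}.

We do not claim that the isomorphism of Theorem~\ref{C} is canonical. We also do not treat torus-equivariant refinements of Theorem~\ref{A}, or the relation with Joyce-Song invariants at a non-generic polarization.

\subsection{Outline of the paper}
Section~\ref{bundle} gives a normal form for $F$. Section~\ref{weights} proves the weight estimate, and Section~\ref{secdol} the Dolbeault theorem. In Section~\ref{secperv} we construct $\cP_M$, and in Section~\ref{secindex} we prove the index formula. Section~\ref{secCY} treats Calabi-Yau threefolds.

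\subsection{Notation and conventions}
\begin{itemize}
\item[--] We work over $\bC$. Reductive groups may be disconnected.
\item[--] A point is stable if its orbit is closed and its stabilizer is finite.
\item[--] Good moduli space morphisms are denoted by $\varpi$. A morphism is strongly \'etale if it is the base change of an \'etale map of good moduli spaces.
\item[--] Moduli stacks of sheaves and complexes are rigidified by $\bC^*$.
\item[--] Direct images are derived, and pullbacks of bundles are often suppressed.
\item[--] $K_0$ is the Grothendieck group of coherent sheaves. By d\'evissage, line bundles on the reduced stack act on it.
\item[--] $\phi_f$ is the perverse vanishing cycle functor, summed over all values of $f$. Characteristic cycles $\CC$ of perverse sheaves are effective.
\end{itemize}

\section{The Obstruction Bundle}\label{bundle}

In this section, we describe the obstruction bundle of \cite{KLS24} by explicit generators.

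\subsection{Kirwan's algorithm}\label{algo}
Let a reductive group $G$ act on a smooth quasi-projective variety $S$, with quasi-projective good quotient $X=S\git G$. Let $\cX=[S/G]$ have pure dimension $n$. A component of $\cX$ without stable points has empty partial desingularization. Until the end of Section~\ref{secdol}, we assume that there is no such component.

Let $d$ be the largest dimension of a stabilizer, and suppose $d>0$. The points with $d$-dimensional stabilizer have closed orbits and form a smooth closed subvariety $Z$. The Kirwan blowup $\hX=[\widehat S/G]$ is the semistable part of the blowup along $Z$. Its stabilizers have dimension $<d$, and $\widehat X=\widehat S\git G\to X$ is projective and an isomorphism away from $Z\git G$. Its exceptional divisor is $\cE=[\bP(N_{Z/S})^{ss}/G]$. Iterating gives the smooth DM stack $\tX$ and a proper map $\pi\colon\tX\to X$ \cite{Kir85}. We write $E=E_d$ for the pullback of $\cE$ to $\tX$, and
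$$c=c_d=\codim(Z\git G,X)=\codim(Z,S)-d,$$
a locally constant function on $Z$. The later steps define $E_e$ and $c_e$ for $e<d$.

Fix $z\in Z$. Let $R$ be the identity component of $G_z$ and $N$ the normal space of $Z$ at $z$. Then $N^R=0$ and $\dim N\git R=c$. By Luna's slice theorem, $\cX$ and $[B\times N/G_z]$ have a common strongly \'etale neighbourhood of $z$ and of the origin, where $B$ is a representation of $G_z/R$. All our constructions commute with strongly \'etale maps and finite \'etale covers. So in local questions we may take $\cX=B\times[N/R]$.

Let $u$ be a nonzero homogeneous invariant of positive degree on $N$, and put $U=\{u=1\}$ and $\cU=[U/R]$. By Euler's formula, $U$ is smooth and $N=\bC v\oplus T_vU$ for $v\in U$. The map $(\xi,v)\mapsto\xi v$ makes
\begin{equation}\label{chart}
B\times\bA^1\times\cU
\end{equation}
a finite \'etale cover of a saturated open substack of $\hX$, and these substacks cover $\hX$. Over \eqref{chart}, the stack $\tX$ is $B\times\bA^1\times\widetilde\cU$ and $E=\{\xi=0\}$. In particular $E=\widetilde\cE$.

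\subsection{A normal form}
We recall the construction of \cite[Sections~2.3, 5.1, 5.2]{KLS24}. One starts with $\Omega_S$ and the map $\sigma_S\colon\Omega_S\to\fg^\vee\otimes\cO_S$ dual to the action. At each step one passes to slices along the center, dividing the bundle by the summand dual to the orbit directions. One then pulls the bundle back to the blowup and takes the subsheaf of sections whose moving part vanishes along the exceptional divisor. After the last step, the kernel of the map to the dual Lie algebra descends to a vector bundle $F=F_\cX$ of rank $n$ on $\tX$. It equals $\Omega_{\tX}$ over the stable locus, so we regard its sections as rational $1$-forms.

\begin{lem}\label{normal}
Over \eqref{chart} we have $F_\cE=\Omega_B\oplus F_\cU$ and
$$F_{\hX}=\Omega_B\oplus\cO\,d\xi\oplus F_\cU,\qquad F_\cX=\Omega_B\oplus\cO\,\xi d\xi\oplus\xi^2F_\cU.$$
\end{lem}

\begin{proof}
The moving part of $\Omega_{B\times N}$ is $\Omega_N$. Since $N=\bC v\oplus T_vU$, its pullback under $(\xi,v)\mapsto\xi v$ is $\cO\,d\xi\oplus\xi\,\Omega_U$. So the first step produces $\Omega_B\oplus\cO\,\xi d\xi\oplus\xi^2\Omega_U$.

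All later centers are products with $B\times\bA^1$, and the slices can be chosen to be such products. The group acts trivially on the first two summands, and they map to zero in $\fr^\vee$. Hence no later step changes them. Multiplication by the invariant function $\xi^2$ identifies $(\Omega_U,\sigma_U)$ with the third summand and its map to $\xi^2\fr^\vee$. So the later steps turn it into $\xi^2F_\cU$. The same reasoning gives $F_{\hX}$ and $F_\cE$.
\end{proof}

The sheaf $F^{\log}=\Omega_{\tX}(\log E)\cap F_{\hX}(E)$ is globally defined, and over \eqref{chart}
\begin{equation}\label{Flog}
F^{\log}=\Omega_B\oplus\cO\,\frac{d\xi}{\xi}\oplus F_\cU.
\end{equation}

\begin{defi}
Put $L=L_\cX=\cO(\sum_ec_eE_e)$ and $\cA^p=\cA^p_\cX=\wedge^pF\otimes L$.
\end{defi}

\begin{lem}\label{props}
\begin{enumerate}
\item $F\subset\Omega_{\tX}$, and $dg$ is a section of $F$ for every function $g$ on $X$.
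\item $\det F\otimes L\cong K_\cX(\sum_eeE_e)$, where $K_\cX=K_S\otimes\det\fg$.
\item An invariant vector field $v$ on $S$ lifts to $\tX$, and its Lie derivative $\mathrm{Lie}_v$ preserves $F$.
\end{enumerate}
\end{lem}

\begin{proof}
All three statements are clear if $d=0$. We may assume them for smaller values of $d$.

(1) The inclusion follows from Lemma~\ref{normal}. As $N$ has no invariant linear forms, $g=g_0+\xi^2g_1$ locally, with $g_0$ a function on $B$ and $g_1$ a function on \eqref{chart}. Then $dg=dg_0+2g_1\xi d\xi+\xi^2dg_1$ lies in $F$.

(2) Since $F_\cU$ has rank $c-1$, we have $\det F_\cX=\det F_{\hX}((1-2c)E)$. Moreover $L_\cX=L_{\hX}(cE)$ and $K_{\hX}=K_\cX((c+d-1)E)$. The three coefficients add up to $d$.

(3) The field $v$ is tangent to every fixed locus $S^R$, hence to $Z$. So it lifts to $\widehat S$ and is tangent to the exceptional divisor. By induction it lifts to $\tX$ and preserves $F_{\hX}$, hence also $F^{\log}(-2E)$. By Lemma~\ref{normal} and (1), $F$ is locally generated by $F^{\log}(-2E)$ and the differentials of $R$-invariant functions $g$ on a slice. Finally $\mathrm{Lie}_v\,dg=d(vg)$.
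\end{proof}

\section{Intersection Cohomology of Linear Quotients}\label{weights}

In this section, we bound the weights of the scaling action on the Hodge cohomology of the intersection complex of a linear quotient.

\subsection{Hodge modules}
For a complex of mixed Hodge modules $\cF$ on $X$, let $\gr^p\DR(\cF)$ be the $p$-th Hodge graded piece of its de Rham complex. We index it so that $\gr^p\DR(\bQ_X)=\Omega^p_X[-p]$ for smooth $X$. For $X$ of pure dimension $n$, put
$$\sH^{p,q}(\cF)=\bH^{p+q}\bigl(X,\gr^p\DR(\cF)\bigr),\qquad I^{p,q}(X)=\sH^{p,q}(\IC_X[-n]).$$
We use the following results of Saito \cite{Sai88,Sai90,Sai00}.
\begin{enumerate}
\item[(H1)] The functor $\gr^p\DR$ commutes with proper direct images. In particular $I^{p,q}(X)=IH^{p,q}(X)$ for projective $X$.
\item[(H2)] If $Y$ is the coarse space of a smooth DM stack $\cY$, then $\IC_Y=\bQ_Y[\dim Y]$ and $\sH^{p,q}(\bQ_Y)=H^q(\cY,\Omega^p_\cY)$, compatibly with pullbacks.
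\item[(H3)] The complex $\gr^p\DR(\IC_X)$ lies in degrees $\leq0$, and its Grothendieck dual is $\gr^{n-p}\DR(\IC_X)$.
\item[(H4)] The decomposition and relative hard Lefschetz theorems hold for projective direct images of pure Hodge modules.
\end{enumerate}
The isomorphisms in (H1)--(H3) are natural, so they respect group actions. A splitting in (H4) need not do so. However, the perverse filtration and the decomposition by strict support are canonical. For a reductive group, (H4) therefore gives a decomposition of $\sH^{p,q}$ as a representation.

\subsection{The weight estimate}
Let $R$ be a connected reductive group of positive dimension and $N$ a representation with stable points. Put $X=N\git R$ and $n=\dim X$. A subscript $k$ denotes the part of weight $k$ for scaling, where linear functions on $N$ have weight one.

\begin{prop}\label{estimate}
If $I^{p,q}(X)_k\neq0$, then $k\geq p-q\geq0$ and $k>2p-n$.
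\end{prop}

\begin{proof}
As $X$ is affine, (H3) gives $p+q\leq n$.

\emph{Step 1: an orbifold over $X$.} Embed $R$ in $SL_r$. Let $T$ be a maximal torus of $R$ and $\mathrm{Fl}$ its flag variety, and put $P=\mathrm{Fl}\times\bP\Hom(\bC^m,\bC^r)$. Let $P^\circ\subset P$ be the locus where the homomorphism is surjective. Choose $m$ so that its complement has codimension $>n+1$.

Only finitely many nontrivial subtori $T'\subset T$ are identity components of $T$-stabilizers on $N\times P$. Choose a strictly dominant weight $\chi$ with $w\chi|_{T'}\neq0$ for all these $T'$ and all $w$ in the Weyl group. Linearize by $\cO(\chi)\boxtimes\cO(b)$ with $b\gg0$. Then each $T'$ acts nontrivially on the fiber over each of its fixed points. Hence semistability equals stability, both for $R$ on $N\times P$ and for $T$ on $P$. Surjective homomorphisms are $SL_r$-stable, so for $b\gg0$ all points of $P^\circ$, and hence of $N\times P^\circ$, are stable \cite[Proposition~2.18]{MFK94}.

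Thus $Y=(N\times P)\git R$ and $Q=P\git T$ have only finite quotient singularities. The map $g\colon Y\to X$ is projective and surjective with connected fibers. The summand of $\pH^n(g_*\bQ_Y)$ with strict support $X$ is $\IC_X$. So $I^{p,q}(X)$ is a $\bC^*$-equivariant subquotient of $H^q(Y,\Omega^p)$. In particular $p,q\geq0$ and $q\leq n$.

\emph{Step 2: the Hodge cohomology of $Y$.} On a smooth $R$-variety, contraction with the action defines the Cartan complex
$$C^p=\bigl[\Omega^p\lra\Omega^{p-1}\otimes\fr^\vee\lra\cdots\lra\cO\otimes\Sym^p\fr^\vee\bigr],$$
placed in degrees $[0,p]$. Where the stabilizers are finite, it resolves the pullback of the sheaf of $p$-forms on the quotient stack. By the codimension bound,
$$H^q(Y,\Omega^p)=\bH^q(N\times P,C^p)^R\qquad(q\leq n).$$
The Hodge numbers of $P$ are concentrated on the diagonal. Hence $\bH^i(P,C^j)=0$ for $i\neq j$, and $\sE=\bigoplus_j\sE^j$ with $\sE^j=\bH^j(P,C^j)$ is a free module over $\Sym\fr^\vee$. We view $\sE$ as an $R$-equivariant vector bundle on $\fr$. The analogous module $\sE_T$ for $T$ is its restriction to $\ft$.

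Filter $C^p$ by the degree of forms on $N$. This shows that $H^q(Y,\Omega^p)$ is the invariant part of the middle cohomology of
\begin{equation}\label{cartan}
\Omega^{p-q+1}(N)\otimes\sE^{q-1}\lra\Omega^{p-q}(N)\otimes\sE^q\lra\Omega^{p-q-1}(N)\otimes\sE^{q+1}.
\end{equation}
Over $x\in\fr$, the differential is contraction with the vector field $v\mapsto xv$. Since $\Omega^i(N)$ has weights $\geq i$, we obtain $p\geq q$ and
$$k\geq p-q\geq2p-n.$$
It remains to exclude equality throughout. So assume $k=p-q$ and $p+q=n$.

\emph{Step 3: restriction to $N^T$.} Put $Q^\circ=P^\circ/T$, which is smooth. The morphism $N^T\times Q^\circ\to Y$ gives a $\bC^*$-equivariant map
$$\mathrm{res}\colon H^q(Y,\Omega^p)\lra H^q(N^T\times Q^\circ,\Omega^p)=H^q(N^T\times Q,\Omega^p)=\Omega^k(N^T)\otimes\sE_T^q.$$
We claim that it is injective in weight $k$. In this weight the first term of \eqref{cartan} vanishes. So a class is an invariant section $\omega$ of $\wedge^kN^\vee\otimes\sE$ on $\fr$ such that $\omega(x)$ is killed by contraction with $xN$ for every $x$. For general $x\in\ft$ we have $N=N^T\oplus xN$. If $\mathrm{res}(\omega)=0$, it follows that $\omega$ vanishes on $\ft$. As $R\cdot\ft$ is dense in $\fr$, we get $\omega=0$. This finishes the proof if $k>s:=\dim N^T$, so let $k\leq s$.

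\emph{Step 4: vanishing on the intersection complex.} The map $\beta\colon N^T\to X$ is finite \cite{Lun75}. It is not surjective, because its image contains no stable orbit. Resolve the rational map $N^T\times Q\dashrightarrow Y$ by a projective modification $\mu\colon Y'\to N^T\times Q$, with $Y'$ smooth and $\mu$ an isomorphism over $N^T\times Q^\circ$. Compose pullback to $Y'$, a retraction $\mu_*\bQ_{Y'}\to\bQ_{N^T\times Q}$, and a projection of $R\Gamma(Q,\bQ)$ to its summand of degree $2q$. This gives a morphism of complexes of Hodge modules
$$\psi\colon g_*\bQ_Y\lra\beta_*\bQ_{N^T}\otimes H^{2q}(Q)[-2q].$$
It induces $\mathrm{res}$ on $\sH^{p,q}$, because $H^q(Q,\Omega^j)=0$ for $j\neq q$.

Let $\sigma\colon\IC_X[-n]\to g_*\bQ_Y$ be the inclusion given by (H4). Since $n-2q=k$, the composite $\psi\sigma$ is an element of
$$\Hom\bigl(\IC_X,\ \beta_*\bQ_{N^T}[s]\otimes H^{2q}(Q)[k-s]\bigr).$$
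Here $\beta_*\bQ_{N^T}[s]$ is a Hodge module with support smaller than $X$. The group vanishes for $k<s$ because it is a negative Ext group, and for $k=s$ because $\IC_X$ is simple.

Now take $\omega\in I^{p,q}(X)_k$, and let $\omega'$ be the component of weight $k$ of $\sigma(\omega)$. Then $\mathrm{res}(\omega')=0$, so $\omega'=0$ by Step~3. But $\omega'$ represents $\omega$ in the equivariant subquotient of Step~1. Hence $\omega=0$.
\end{proof}

\begin{cor}\label{punctured}
Let $X^\circ$ be the complement of the vertex in $X$.
\begin{enumerate}
\item $I^{p,q}(X^\circ)_k=0$ if $0<k\leq2p-n$ or $2p-n\leq k<0$.
\item $I^{p,q}(X^\circ)_0=0$ unless $q=p<n/2$ or $q+1=p>n/2$.
\end{enumerate}
\end{cor}

\begin{proof}
Local cohomology at the vertex, graded local duality and (H3) give an exact sequence
$$I^{p,q}(X)_k\lra I^{p,q}(X^\circ)_k\lra\bigl(I^{n-p,n-q-1}(X)_{-k}\bigr)^\vee.$$
The first term vanishes unless $k\geq0$ and $k>2p-n$. The last vanishes unless $k\leq0$ and $k<2p-n$. For $k=0$, the first also requires $q=p$ and the last requires $q+1=p$.
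\end{proof}

\section{The Dolbeault Theorem}\label{secdol}

In this section, we prove an equivariant form of Theorem~\ref{C}. We return to the situation of Subsection~\ref{algo}. Suppose that $G$ is normal in a reductive group $H$ acting on $S$, and put $\Gamma=H/G$. Assume that
\begin{itemize}
\item[$(*)$] the cohomology of every $\Gamma$-equivariant coherent sheaf on $X$ contains each irreducible representation of $\Gamma$ with finite multiplicity.
\end{itemize}
This holds for projective $X$, and for cones and punctured cones when $\Gamma$ contains the scalings. It passes to varieties that are equivariantly proper over $X$.

\begin{thm}\label{dolbeault}
Under $(*)$, the representations $H^q(\tX,\cA^p_\cX)$ and $I^{p,q}(X)$ of $\Gamma$ are isomorphic for all $p,q$.
\end{thm}

For $d=0$ this is (H2). In the rest of the section $d>0$, and we assume the theorem for all smaller values of $d$. We write as though $H$ permutes the components of $Z$ transitively. In general, all terms supported on $Z$ are to be summed over the orbits of components. Put $h=\lfloor c/2\rfloor$.

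\subsection{The fibers of the exceptional divisor}
Let $E_z$ be the partial desingularization of $\cE_z=[\bP(N)^{ss}/R]$. The partial desingularization of $[N/R]$ is the total space of $\cO(-1)$ over $E_z$. By \eqref{Flog}, the bundle $\wedge^iF^{\log}\otimes L_{\cE_z}$ on it has local frames that are invariant under scaling. So it is the pullback of a bundle $\cG^i$ on $E_z$, and the residue gives an exact sequence
\begin{equation}\label{residue}
0\lra\cA^i_{\cE_z}\lra\cG^i\lra\cA^{i-1}_{\cE_z}\lra0.
\end{equation}

\begin{lem}\label{fiber}
\begin{enumerate}
\item $H^*(E_z,\cG^i(k))=0$ if $0<k\leq2i-c$ or $2i-c\leq k<0$.
\item $H^q(E_z,\cA^i)=0$ for $q\neq i$. The connecting map $\ell_i\colon H^{i-1}(E_z,\cA^{i-1})\to H^i(E_z,\cA^i)$ of \eqref{residue} is injective for $i\leq h$ and surjective for $i>h$.
\end{enumerate}
\end{lem}

\begin{proof}
Outside the null cone of $N$, stabilizers have dimension $<d$. So the induction hypothesis gives $H^q(E_z,\cG^i(k))\cong I^{i,q}((N\git R)^\circ)_k$. Now (1) is Corollary~\ref{punctured}(1). For (2), apply Corollary~\ref{punctured}(2) to
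$$H^{q-1}(\cG^i)\lra H^{q-1}(\cA^{i-1})\lra H^q(\cA^i)\lra H^q(\cG^i).$$
The middle map is surjective for $q>i$ and injective for $q<i$. This gives the vanishing, by increasing and decreasing induction on $i$ respectively. For $q=i$, the map is injective if $2i\leq c$ and surjective if $2i\geq c$.
\end{proof}

Let $\cZ$ be the smooth DM stack obtained from $[Z/G]$ by dividing out the identity components of the stabilizers. Its components are components of stacks $[S^R/(N_G(R)/R)]$. The map $E\to\cZ$ is an \'etale locally trivial fibration with fiber $E_z$. The spaces $H^j(E_z,\cA^j)$ form a vector bundle $\cH_j$ on $\cZ$. The spaces $IH^k(\bP(N)\git R)$ form a local system $\bL^k$ on $\cZ$.

\begin{lem}\label{assoc}
The local system $\bL^k$ is zero for odd $k$, and $\bL^{2j}$ has Hodge type $(j,j)$. There are $\Gamma$-equivariant isomorphisms $\cH_j\cong\bL^{2j}\otimes\cO_\cZ$. The map $\ell_j\colon\cH_{j-1}\to\cH_j$ is equivariantly split injective for $j\leq h$ and split surjective for $j>h$.
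\end{lem}

\begin{proof}
Let $\Gamma_z\subset\mathrm{Aut}(R)\times GL(N)$ be the automorphism group of the pair $(R,N)$. As $R$ is connected and acts with finite kernel, $\Gamma_z$ embeds in $GL(N)$. Its identity component is generated by the image of $R$ and the centralizer of that image, so $\Gamma_z$ is reductive. The induction hypothesis for $R\subset R\rtimes\Gamma_z$ acting on $\bP(N)^{ss}$ gives isomorphisms of $\Gamma_z$-modules $H^q(E_z,\cA^p)\cong IH^{p,q}(\bP(N)\git R)$. With Lemma~\ref{fiber}, this proves the first assertion.

The pairs $(G^0_{z'},N_{z'})$ for $z'\in Z$ form an \'etale locally trivial family. Their isomorphisms with $(R,N)$ form an $H$-equivariant $\Gamma_z$-torsor over $Z$. The pullbacks to $Z$ of $\cH_j$, $\bL^{2j}\otimes\cO$ and $\ell_j$ are associated with this torsor. The remaining assertions follow, since injections and surjections of $\Gamma_z$-modules split.
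\end{proof}

\subsection{The two blowup formulas}
Put
$$D_j^{p,q}=H^{q-j}(\cZ,\Omega^{p-j}_\cZ\otimes\cH_j),\qquad D^{p,q}=\bigoplus_{j>h}D_j^{p,q}\oplus\bigoplus_{j<h}D_j^{p-1,q-1}.$$
All isomorphisms below are isomorphisms of $\Gamma$-modules. Let $\overline E$ be the good moduli space of $\cE$.

\begin{lem}\label{ICside}
$I^{p,q}(\overline E)\cong\bigoplus_jD_j^{p,q}$ and $I^{p,q}(\widehat X)\cong I^{p,q}(X)\oplus D^{p,q}$.
\end{lem}

\begin{proof}
We use the same letter for a local system on $\cZ$ and its direct image on $Z\git G$. By Lemma~\ref{assoc}, $\sH^{p,q}(\bL^{2j}[-2j])\cong D_j^{p,q}$. The first formula follows from (H4) for $\overline E\to Z\git G$.

\'Etale locally, $\rho\colon\widehat X\to X$ is a finite quotient of a product with $B$. So (H4) gives
$$\rho_*\IC_{\widehat X}[-n]\cong\IC_X[-n]\oplus\bigoplus_k\bT^k[-k]$$
for local systems $\bT^k$ on $\cZ$. By \eqref{chart}, $\IC_{\widehat X}[-n]$ restricts to $\IC_{\overline E}[1-n]$ on $\overline E$. The stalks of $\IC_X[-n]$ along $Z\git G$ vanish in degrees $\geq c$. Hence $\bT^k=\bL^k$ for $k\geq c$. For $k\leq c$, hard Lefschetz for $\rho$ and for $\overline E\to Z\git G$, with respect to $\cO(-E)$, gives
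$$\bT^k\cong\bL^{2c-k}(c-k)\cong\bL^{k-2}(-1).$$
So the extra summands are $\bL^{2j}[-2j]$ for $j>h$ and $\bL^{2j}(-1)[-2j-2]$ for $j<h$.
\end{proof}

\begin{lem}\label{Aside}
$H^q(\tX,\cA^p_{\hX})\cong H^q(\tX,\cA^p_\cX)\oplus D^{p,q}$.
\end{lem}

\begin{proof}
\emph{Step 1: a change of lattice.} Put $\cB=\wedge^pF^{\log}\otimes L_{\hX}$. Inside the sheaf of rational $p$-forms, define
$$\cA'=\cA^p_\cX+\cB(-E),\qquad\cC=\cA'\cap\cB.$$
In the local model $B\times[N/R]$, Lemma~\ref{normal} shows that each of these sheaves has the form $\bigoplus_i\Omega_B^{p-i}\boxtimes\cG^i(-e_iE)$, with the following exponents:
$$\begin{array}{c|cccc}
&\cB&\cA^p_\cX&\cA'&\cC\\ \hline
e_i\text{ for }i\leq h&0&2i-c&2i-c&0\\
e_i\text{ for }i>h&0&2i-c&1&1
\end{array}$$
Thus $\cA'/\cA^p_\cX$ is locally an iterated extension of sheaves $\Omega_B^{p-i}\boxtimes\cG^i(k)$ on $B\times E_z$ with $0<k<2i-c$. The same holds for $\cA'/\cC$ with $2i-c\leq k<0$. By Lemma~\ref{fiber}(1), both quotients are killed by $\pi_*$. Therefore
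\begin{equation}\label{AC}
H^q(\tX,\cA^p_\cX)\cong H^q(\tX,\cC).
\end{equation}

\emph{Step 2: a filtration on $E$.} We have $\cB(-E)\subset\cA^p_{\hX}\subset\cB$, and the successive quotients form the residue sequence
\begin{equation}\label{resE}
0\lra\cA^p_\cE\lra\cB|_E\lra\cA^{p-1}_\cE\lra0.
\end{equation}
The subbundle $\Omega_\cZ$ of $F_\cE$ and of $F^{\log}|_E$ defines increasing filtrations $\Phi$ on these three sheaves. Here $\Phi_j$ consists of the forms of degree $\leq j$ along the fibers of $E\to\cZ$. By Lemma~\ref{fiber}(2), $H^q(E,\gr^\Phi_j\cA^p_\cE)=D_j^{p,q}$. By the induction hypothesis for $\cE$ and Lemma~\ref{ICside},
$$H^q(E,\cA^p_\cE)\cong\bigoplus_jD_j^{p,q}.$$
Multiplicities are finite, so the spectral sequence of $\Phi$ degenerates. Hence $H^q(E,\Phi_b\cA^p_\cE/\Phi_a\cA^p_\cE)$ is filtered with graded pieces $D_j^{p,q}$ for $a<j\leq b$.

The sequence \eqref{resE} restricts to exact sequences $0\to\Phi_j\to\Phi_j\to\Phi_{j-1}\to0$. Its $j$-th graded piece is the tensor product of $\Omega_\cZ^{p-j}$ with the family of sequences \eqref{residue}. So the connecting map $\ell$ of \eqref{resE} is filtered, and its graded pieces $D_{j-1}^{p-1,q-1}\to D_j^{p,q}$ are induced by $\pm\ell_j$. By Lemma~\ref{assoc},
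\begin{align}
\ell&\colon H^{q-1}(\Phi_{h-1}\cA^{p-1}_\cE)\lra H^q(\Phi_h\cA^p_\cE)&&\text{is injective,}\label{inj}\\
\ell&\colon H^{q-1}(\cA^{p-1}_\cE)\lra H^q(\cA^p_\cE/\Phi_h)&&\text{is surjective.}\label{surj}
\end{align}

\emph{Step 3: comparison.} Put $\cC'=\cC\cap\cA^p_{\hX}$. Since $\cC/\cB(-E)=\Phi_h(\cB|_E)$, we have exact sequences
$$0\to\cC'\to\cA^p_{\hX}\to\cA^p_\cE/\Phi_h\to0,\qquad0\to\cC'\to\cC\to\Phi_{h-1}\cA^{p-1}_\cE\to0.$$
The map \eqref{surj} factors through $H^q(\cA^p_{\hX})$. So the first sequence is short exact on each $H^q$, and
$$H^q(\cA^p_{\hX})\cong H^q(\cC')\oplus\bigoplus_{j>h}D_j^{p,q}.$$
The connecting map of the second sequence, followed by $H^q(\cC')\to H^q(\Phi_h\cA^p_\cE)$, is \eqref{inj}. So it is injective for every $q$, and
$$H^q(\cC')\cong H^q(\cC)\oplus\bigoplus_{j<h}D_j^{p-1,q-1}.$$
Together with \eqref{AC}, these prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dolbeault}]
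The induction hypothesis for $\hX$ and Lemmas~\ref{ICside} and \ref{Aside} give
$$H^q(\tX,\cA^p_\cX)\oplus D^{p,q}\cong I^{p,q}(X)\oplus D^{p,q}.$$
By $(*)$ we may cancel $D^{p,q}$.
\end{proof}

\section{A Perverse Sheaf on the Good Moduli Space}\label{secperv}

In this section, we construct $\cP_M$. The definition is intrinsic, so no gluing of charts is needed.

\subsection{Charts and orientations}
The following definition collects the cases in which $\tM$ and $\cO^\vir_{\tM}$ have been constructed. The name is taken from \cite{Sav23}.

\begin{defi}\label{DTtype}
A \emph{stack of DT type} is a d-critical Artin stack $\cM$ of finite type \cite{Joy15}, with affine diagonal and a proper good moduli space $M$, which is one of the following: a projective GIT quotient stack as in \cite{KLS24}, the truncation of a $(-1)$-shifted symplectic stack, or a rigidified stack of semistable complexes as in \cite{Sav23}.
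\end{defi}

A \emph{chart} $(S,G,f)$ consists of a reductive group $G$, a smooth affine $G$-variety $S$, an invariant function $f$, and a strongly \'etale map of d-critical stacks $[\Crit(f)/G]\to\cM$. Every closed point of $\cM$ is the image of a fixed point in some chart \cite{KLS24,Sav23}. We keep the notation $\cX$, $X$ and $n$, but now allow the stable locus to be empty.

The canonical bundle $K_\cM$ is a line bundle on $\cM^\red$, equal to $K_\cX^2$ on a chart \cite{Joy15}. An orientation is a square root of it. A \emph{weak orientation} is a line bundle $\cK$ on $\cM^\red$ such that the stabilizer of each closed point acts on $\cK^2$ and $K_\cM$ by the same character. Then $\cK^2\otimes K_\cM^{-1}$ descends to $M^\red$ \cite[Theorem~10.3]{Alp13}, so locally on $M$ the bundle $\cK$ underlies an orientation.

At a fixed point of a chart, $G$ acts on $\cK\otimes K_\cX^{-1}$ by a character $\epsilon\colon G\to\{\pm1\}$. After passing to an \'etale neighbourhood in $X$, we have $\cK\cong K_\cX\otimes\epsilon$, compatibly with the squares if $\cK$ is an orientation. We then call $(S,G,f,\epsilon)$ an \emph{oriented chart}.

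We also view $\epsilon$ as a local system on $\cX$. The complex $\varpi_*\epsilon[n]$ is perverse on the stable locus $X^s$. Let $\IC_{X,\epsilon}$ be its intermediate extension to $X$. If there are stable points, this is the $\epsilon$-isotypic part of the direct image of $\IC_{S\git G^0}$. Otherwise it is zero.

\subsection{The construction}
Let $\cM$ be oriented. By \cite[Theorem~4.8]{BBBJ15}, it carries a perverse sheaf $\phi_\cM$ that equals $\phi_f(\epsilon[n])$ on oriented charts.

A filtration in $\cM$ is a map $[\bA^1/\bC^*]\to\cM$. It is nontrivial if it is nontrivial on the stabilizer of the origin. The stack of filtrations commutes with base change on $M$. For $[S/G]$ with $S$ affine, it is the disjoint union of the stacks $[S_\tau^+/P_\tau]$ over conjugacy classes of cocharacters $\tau$, where $S_\tau^+$ is the attracting locus and $P_\tau$ the parabolic subgroup \cite{HL14}. In particular, \'etale locally on $M$, evaluation at $1$ is a proper map $e$ on each connected component.

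\begin{defi}
The perverse sheaf $\cP_M$ is the quotient of $\pH^0(\varpi_*\phi_\cM)$ by the sum of the images of the maps
$$\pH^0(\varpi_*e_*e^!\phi_\cM)\lra\pH^0(\varpi_*\phi_\cM).$$
The sum is formed \'etale locally on $M$, over the components of the stack of nontrivial filtrations.
\end{defi}

\begin{thm}\label{perverse}
On every oriented chart, $\cP_M\cong\phi_f(\IC_{X,\epsilon})$.
\end{thm}

\begin{proof}
First let $f=0$. We use mixed Hodge modules on stacks \cite{Tub24} and write $\cF=\epsilon[n]$. By \cite[Theorem~1.1]{Kin24}, $\varpi_*$ preserves purity. So $\pH^0(\varpi_*\cF)$ is pure of weight $n$, hence semisimple. Let $i$ be the inclusion of the non-stable locus of $\cX$, and $j$ that of $X^s$ in $X$. There is an exact sequence
$$\pH^0(\varpi_*i_*i^!\cF)\lra\pH^0(\varpi_*\cF)\lra\pH^0(j_*j^*\varpi_*\cF).$$
The last term has no subobject supported on $X\setminus X^s$. So the cokernel of the first arrow is $\IC_{X,\epsilon}$.

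By the Hilbert-Mumford criterion, the non-stable locus is the image of the nontrivial filtrations. Let $e$ be the evaluation map of finitely many components that cover it. The fibers of $e$ are projective, so their reduced cohomology in degree $k$ has weights $\leq k$. Dually, the cone of $e_*e^!\cF\to i_*i^!\cF$ has weights $>n$. As $\varpi_*$ does not lower weights, $\pH^0(\varpi_*e_*e^!\cF)$ and $\pH^0(\varpi_*i_*i^!\cF)$ have the same image in the pure module $\pH^0(\varpi_*\cF)$. This proves the case $f=0$.

For general $f$, the stack of filtrations of $[\Crit(f)/G]$ is the base change of that of $\cX$. Since $\phi_f$ is exact, it suffices to see that the natural exchange maps
$$\phi_f\varpi_*\lra\varpi_*\phi_f,\qquad\phi_f\varpi_*e_*e^!\lra\varpi_*e_*e^!\phi_f$$
are invertible; they are compatible with the counit $e_*e^!\to\mathrm{id}$. The first is invertible for every good moduli morphism with affine diagonal \cite[Appendix~A]{Kin24}. For the second, factor $\varpi\circ e$ as
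$$[S_\tau^+/P_\tau]\xrightarrow{\ \gr\ }[S^\tau/G^\tau]\lra S^\tau\git G^\tau\lra X.$$
The last map is finite \cite{Lun75}, and the middle one is a good moduli morphism. The functor $\gr_*e^!$ is hyperbolic localization, whose exchange map with vanishing cycles is invertible \cite{Ric19,Des25}.
\end{proof}

For a weak orientation, we define $\nu\colon M\to\bZ$ locally as the pointwise Euler characteristic of $\cP_M$. By the theorem, it depends only on the characters $\epsilon$, so it is globally defined.

\begin{rmk}\label{BPS}
Suppose that $\cM$ is almost orthogonal of central rank zero in the sense of \cite{BDIKP25}, as is the case for semistable sheaves with a generic polarization. Their integrality theorem for smooth stacks gives $\pH^0(\varpi_*\epsilon[n])=\IC_{X,\epsilon}$. So $\cP_M=\pH^0(\varpi_*\phi_\cM)$ is the BPS sheaf.
\end{rmk}

\section{The Index Formula}\label{secindex}

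In this section, we prove Theorem~\ref{A}(2). Let $\cM$ be of DT type, with a weak orientation $\cK$.

\subsection{The twisted virtual structure sheaf}
We use the following description from \cite{KLS24,Sav23,KS21}. Over a chart, $\tM$ is the zero scheme in $\tX$ of $df$, viewed as a section of $F$. The obstruction sheaf $\Ob$ is the cokernel of the derivative $T_{\tX}\to F$ of this section along its zero scheme. Let $C_f\subset F$ be the normal cone of the zero scheme. Charts are compared through equivariant unramified maps between the varieties $S$, and the obstruction sheaves are identified by pullback of forms. The cones $C_f$ are the preimages of a closed substack $\fc$ of the sheaf stack $\Ob$. The class $\cO^\vir_{\tM}$ is the alternating sum of the Koszul homology sheaves of $\cO_\fc$ along the zero section.

Exceptional divisors pull back to exceptional divisors under these comparisons. The resulting line bundles $\cO(E_d)$ on $\tM$ are the tautological bundles of the intrinsic blowups (see also \cite{HRS22}). Put
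$$\cL=\cK\Bigl(\sum_dd\,E_d\Bigr),\qquad\Ohat_{\tM}=\cO^\vir_{\tM}\otimes\cL.$$
On an oriented chart, $\cL$ is the restriction of $\det F\otimes L\otimes\epsilon$ by Lemma~\ref{props}(2).

\begin{lem}\label{lambda}
There is a homomorphism $\lambda\colon\pi^*\Omega_M\to\Ob$ which on every chart sends $dg$ to the class of $dg\in\Gamma(F)$, for each function $g$ on $X$.
\end{lem}

\begin{proof}
The map $g\mapsto[dg]$ is a derivation, compatible with pullback of forms between charts. It remains to show that it vanishes on the ideal of $\Crit(f)\git G$. By the Reynolds operator, an element of this ideal is $g=v(f)$ for an invariant vector field $v$. Write $df=\sum a_is_i$ in a local frame $s_i$ of $F$. By Lemma~\ref{props}(3),
$$dg=\mathrm{Lie}_v\,df\equiv\sum v(a_i)s_i\pmod{(a_1,\dots,a_n)F}.$$
The right side is the image of $v$ under $T_{\tX}\to F$.
\end{proof}

\subsection{Characteristic cycles in a chart}
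Fix $(S,G,f,\epsilon)$ and a closed embedding of $X$ in a smooth affine variety $A$ of dimension $a>\dim X$. Lemma~\ref{props}(1) gives maps
$$F\xleftarrow{\ \lambda\ }\tX\times_AT^*A\xrightarrow{\ \pi\ }T^*A.$$
Using the derived pullback, define a bounded coherent complex on $T^*A$ by
$$\cN_f=\pi_*\bigl(\lambda^*\cO_{C_f}\otimes\det F\otimes L\otimes\epsilon\bigr).$$
Note that $C_0$ is the zero section of $F$.

\begin{lem}\label{isotropic}
The support of $\cN_f$ has dimension at most $a$.
\end{lem}

\begin{proof}
The cone $C_f$ is the limit of the graphs of $df/t$ as $t\to0$. So the bundle map $F\to T^*\tX$ sends it into the limit $C'$ of the same graphs in $T^*\tX$. This limit is conic Lagrangian \cite[Section~4]{Beh09}, so the Liouville form vanishes on the smooth locus of every subvariety of $C'$. The Liouville forms of $T^*\tX$ and $T^*A$ have the same pullback to $\tX\times_AT^*A$. Hence $\pi(\lambda^{-1}C_f)$ is isotropic.
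\end{proof}

Let $[\cN_f]$ be the alternating sum of the $a$-dimensional support cycles of the cohomology sheaves of $\cN_f$.

\begin{prop}\label{cc0}
$[\cN_0]=\CC(\IC_{X,\epsilon})$.
\end{prop}

\begin{proof}
If $A$ is enlarged to $A'$, both sides are pulled back along $T^*A'|_A\to T^*A$. Two embeddings are locally dominated by a third. So the statement is independent of $A$ and \'etale local on $X$. It is also unaffected by taking a product with a smooth variety.

By Luna's theorem, we may therefore assume that $S$ is a representation with $S^G=0$. Both sides vanish if it has no stable points. Nonzero vectors have stabilizers smaller than $G$. By noetherian induction on closed subgroups, we may assume the equality away from the vertex of $X$. Embed $X$ in a vector space $A$ by homogeneous invariants of positive degrees $w_1,\dots,w_a$. Then
$$[\cN_0]-\CC(\IC_{X,\epsilon})=m\,[T_0^*A]\qquad\text{for some }m\in\bZ.$$

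Let $\bC^*\times\bC^*$ act on $T^*A$ by scaling $S$ and by scaling the fibers. Let $\cN'$ be the associated graded of the filtered right $D_A$-module underlying $\IC_{X,\epsilon}$. It is an equivariant coherent sheaf on $T^*A$ with cycle $\CC(\IC_{X,\epsilon})$. Use the Koszul resolutions of the zero sections and the identity $\wedge^{n-p}F^\vee\otimes\det F=\wedge^pF$. The derived restrictions of $\cN_0$ and $\cN'$ to $A$ are then
$$\bigoplus_p\pi_*(\cA^p\otimes\epsilon)[n-p]\qquad\text{and}\qquad\bigoplus_p\gr^p\DR(\IC_{X,\epsilon}).$$
After one shift of the grading of $\cN'$, the second $\bC^*$ acts with the same weight on the two $p$-th terms.

Apply Theorem~\ref{dolbeault} to $G^0\subset G\times\bC^*$ and take $\epsilon$-isotypic parts. It shows that the $p$-th terms have the same Hilbert series. Hence $\cN_0$ and $\cN'$ have the same class in the equivariant $K$-theory of the vector space $T^*A$. For a complex supported in codimension $\geq a$, the degree $a$ part of the equivariant Chern character is the equivariant class of its cycle. So $m[T_0^*A]$ has class zero. The class of $T_0^*A$ is $\pm w_1\cdots w_a\,t^a\neq0$, where $t$ is the parameter of the first $\bC^*$. Thus $m=0$.
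\end{proof}

\begin{prop}\label{ccf}
$[\cN_f]=\CC(\phi_f\IC_{X,\epsilon})$.
\end{prop}

\begin{proof}
Extend $f$ to $A$. The closure of the graphs of $df/t$ in $F\times\bA^1$ is flat over $\bA^1$, with special fiber $C_f$. Applying the definition of $\cN_f$ to this family gives a complex on $T^*A\times\bA^1$. Its derived fiber at $0$ is $\cN_f$, and over $t\neq0$ it is the translate of $\cN_0$ by $df/t$. By Lemma~\ref{isotropic}, all fibers of its support have dimension $\leq a$. So taking cycles commutes with restriction to $t=0$ \cite[Lemma~A.2.7]{Ful98}, and by Proposition~\ref{cc0}
$$[\cN_f]=\lim_{t\to0}\bigl(\CC(\IC_{X,\epsilon})+df/t\bigr).$$
For a conic Lagrangian $\Lambda$, the limit of $\Lambda+df/t$ is the normal cone in $\Lambda$ of its intersection with the graph of $df$. Its projectivization is the exceptional divisor of the blowup of $\Lambda$ along that graph. Massey's theorem \cite[Theorem~2.10]{Mas00} says that, for the characteristic cycle of a constructible complex, this exceptional divisor is the projectivized characteristic cycle of the vanishing cycles. Since $\dim X<a$, neither cycle has a component in the zero section, and the proposition follows.
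\end{proof}

\subsection{$K$-theory on sheaf stacks}
To globalize, we need complexes on the sheaf stacks $\Ob$ and $\Omega_M$. For a GIT quotient these sheaves are quotients of global vector bundles, and one may work on their total spaces. In general we use the following device.

Let $Y$ be a DM stack of finite type and $\cG$ a complex on $Y$ with coherent cohomology in degrees $\leq0$. Let $\bV(\cG)$ be the derived prestack that sends a derived affine scheme over $Y$ to the space of sections of the derived pullback of $\cG$. A \emph{presentation} is a vector bundle $\cV$ on an \'etale $Y$-stack, with a map to $\cG$ that is surjective on $\cH^0$. It gives a map $\cV\to\bV(\cG)$.

Over an affine scheme, a presentation extends to a resolution by vector bundles. Then $\bV(\cG)$ is the colimit of the simplicial vector bundle given by the Dold-Kan correspondence. Its face maps are linear surjections, hence flat. So quasi-coherent complexes on $\bV(\cG)$ have a $t$-structure, for which the pullbacks to presentations are exact and jointly conservative. Let $D(\cG)$ consist of the complexes whose pullbacks are bounded and coherent. We have three operations, all computed on presentations:
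\begin{itemize}
\item[--] restriction to the zero section, $0^*\colon D(\cG)\to D^b_{\mathrm{coh}}(Y)$;
\item[--] pullback $D(\cG)\to D(\cG')$ along a map $\cG'\to\cG$;
\item[--] direct image $b_*\colon D(Lb^*\cG)\to D(\cG)$ along a proper map $b\colon Y'\to Y$.
\end{itemize}
The first two preserve boundedness because linear maps of vector bundles have finite Tor dimension. The last two commute with $0^*$, by functoriality and base change. If $\cG$ is a sheaf, a coherent sheaf on its sheaf stack in the sense of \cite[Section~2]{KS21} is a compatible system of sheaves on presentations. It gives an object $\cF$ of the heart of $D(\cG)$, and the cohomology sheaves of $0^*\cF$ are its Koszul homology sheaves.

Call an object of the heart \emph{small} if its support on every presentation $\cV$ has dimension $\leq\rk\cV$. A class $\alpha$ in the Grothendieck group of small sheaves has a cycle $[\alpha]$ of dimension $\rk\cV$ on each presentation. These cycles are compatible under flat pullback, so their vanishing can be checked on one covering family.

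\begin{lem}\label{devissage}
Let $Y$ be a proper algebraic space. If $[\alpha]=0$, then $0^*\alpha=0$ in $K_0(Y)$.
\end{lem}

\begin{proof}
Suppose first that $Y$ is projective. Then there is a global presentation $\cV$. The pullback of $\alpha$ to $\cV$ is a combination of structure sheaves of subvarieties of dimension $<\rk\cV$. The Chow groups of $\cV$ vanish in these dimensions, and they surject onto the graded pieces of the dimension filtration of $K_0(\cV)$ \cite[Example~15.1.5]{Ful98}. So the pullback is zero.

In general, let $\alpha$ be a combination of small sheaves supported over a closed subset $Z\subset Y$. We use noetherian induction on $Z$. Let $Z_1$ be an irreducible component, with its reduced structure. By Chow's lemma, there is a birational map $b\colon Y'\to Z_1$ from a projective variety. Choose a dense open $Z^\circ\subset Z_1$ that misses the other components and over which $b$ is an isomorphism.

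After filtering the sheaves, we may write $\alpha=\sum n_i\cF_i+\alpha_0$, where the $\cF_i$ are killed by the ideal of $Z_1$ and $\alpha_0$ is supported over $Z\setminus Z^\circ$. Let $\cF_i'$ be the quotient of $\cH^0(b^*\cF_i)$ by the sections supported over the complement of $Z^\circ$, and put $\alpha'=\sum n_i\cF_i'$. The $\cF'_i$ are small, and $[\alpha']$ is the closure of the restriction of $[\alpha]$ over $Z^\circ$. So $[\alpha']=0$, and $0^*\alpha'=0$ by the projective case.

The natural maps $\cF_i\to b_*\cF_i'$ are isomorphisms over $Z^\circ$. Hence $\alpha-b_*\alpha'$ is a combination of small sheaves supported over $Z\setminus Z^\circ$. Its cycle is $[\alpha]-b_*[\alpha']=0$. By induction, $0^*\alpha=b_*0^*\alpha'=0$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{index}
Let $\cM$ be a weakly oriented stack of DT type. Then $\pi_*\Ohat_{\tM}$ is the class of an integral zero-cycle on $M$ of degree $\chi(M,\nu)$. If $M$ is projective, this cycle can be taken to be the zero-dimensional Chern-Schwartz-MacPherson class of $\nu$. If $\cM$ is oriented, then
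$$\chi\bigl(\tM,\Ohat_{\tM}\bigr)=\chi(M,\nu)=\sum_i(-1)^i\dim\bH^i(M,\cP_M).$$
\end{thm}

\begin{proof}
Lemma~\ref{lambda} gives a map $\lambda\colon L\pi^*\Omega_M\to\Ob$. Consider the class
$$\alpha=\pi_*(\lambda^*\cO_\fc\otimes\cL)$$
on $\bV(\Omega_M)$. To form the tensor product, we filter the cohomology sheaves of $\lambda^*\cO_\fc$ by powers of the nilradical of $\tM$. Then $0^*\alpha=\pi_*\Ohat_{\tM}$.

An oriented chart and an embedding $X\subset A$ give presentations of $\Omega_M$ by $\Omega_A$ and of $\Ob$ by $F$. On these, $\alpha$ is the class of $\cN_f$. By the proof of Lemma~\ref{isotropic}, $\alpha$ is a combination of small sheaves. By Proposition~\ref{ccf} and Theorem~\ref{perverse}, its cycle is the characteristic cycle of the constructible function $\nu$.

Let $g\colon Y\to M$ be a map from a connected smooth projective variety. Put $\alpha_Y=g_*(dg)^*\cO_Y$, where $Y\subset T^*Y$ is the zero section and $dg\colon Lg^*\Omega_M\to\Omega_Y$. By the direct image formula for characteristic cycles \cite{Lau83}, $\alpha_Y$ is a combination of small sheaves and $[\alpha_Y]=\CC(g_*\bQ_Y[\dim Y])$. Moreover $0^*\alpha_Y=g_*\sum_i(-1)^i[\wedge^iT_Y]$ is the class of the zero-cycle $g_*c_{\mathrm{top}}(\Omega_Y)$.

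By Chow's lemma, resolution of singularities and noetherian induction, there are such maps $g_i\colon Y_i\to M$ and integers $n_i$ with
$$\nu=\sum_in_i(-1)^{\dim Y_i}g_{i*}1_{Y_i}.$$
Then $\alpha-\sum n_i\alpha_{Y_i}$ has zero cycle. By Lemma~\ref{devissage}, $\pi_*\Ohat_{\tM}$ is the class of $\sum n_i\,g_{i*}c_{\mathrm{top}}(\Omega_{Y_i})$. This cycle has degree $\sum n_i(-1)^{\dim Y_i}\chi(Y_i)=\chi(M,\nu)$. For projective $M$ it is the Chern-Schwartz-MacPherson class, by the functoriality of that class. The last equality holds because $M$ is compact.
\end{proof}

\begin{exam}\label{example}
Let $G=\{t_1t_2t_3=1\}\subset(\bC^*)^3$ act on $S=\bC^3$. Let $f=(xyz)^k$ with $k\geq1$, and $\cM=[\Crit(f)/G]$. Here $X=\bA^1$ has the coordinate $u=xyz$, and $M$ is supported at a point. There is one blowup, with $d=2$ and $c=1$. We have $\tX=[\bA^1/\mu_3]$ and $F=\cO\,\xi d\xi$. Since $df=3k\,\xi^{3k-2}\cdot\xi d\xi$,
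$$\tM=\bigl[\Spec\bigl(\bC[\xi]/(\xi^{3k-2})\bigr)/\mu_3\bigr],\qquad\cL=\cO\,d\xi.$$
Therefore
$$\deg[\tM]^\vir=k-\tfrac23,\qquad\chi\bigl(\cO^\vir_{\tM}\bigr)=k,\qquad\chi\bigl(\Ohat_{\tM}\bigr)=k-1.$$
The last number is the Milnor number of $u^k$, in agreement with Theorem~\ref{index}. As $K_\cX$ is trivial, the example also shows that the exceptional divisors cannot be dropped from \eqref{twist}.
\end{exam}

\section{Calabi-Yau Threefolds and Deformation Invariance}\label{secCY}

In this section, $\cM$ is one of the moduli stacks of Theorem~\ref{B}. It has an orientation \cite{NO16,JU21}. In families it is more convenient to use the following weak orientation.

\begin{lem}\label{weak}
Let $I_0$ be a perfect complex on $W$ of Chern character $\gamma$. The line bundle with fiber $\det R\Hom(I_0,I)$ at $I$ is a weak orientation of $\cM$.
\end{lem}

\begin{proof}
Scalars act on this line with weight $\chi(\gamma,\gamma)=0$, so the bundle descends to the rigidified stack. A closed point is a polystable object $I=\bigoplus I_i\otimes V_i$. Its stabilizer $\prod GL(V_i)/\bC^*$ acts on $K_\cM$ as it acts on $(\det\Ext^1(I,I))^{-2}$. Serre duality gives $\chi(I_j,I_i)=\dim\Ext^1(I_i,I_j)-\dim\Ext^1(I_j,I_i)$. Hence the character of $(\det\Ext^1(I,I))^{-1}$ is $\prod_i(\det V_i)^{\chi(I,I_i)}$. This is also the character of $\det R\Hom(I_0,I)$.
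\end{proof}

\begin{thm-defi}[Integral DT invariant via Kirwan blowups]\label{IDT}
The integer
$$\mathrm{IDT}_\gamma(W):=\chi\bigl(\tM,\Ohat_{\tM}\bigr)$$
is independent of the weak orientation. It equals $\chi(M,\nu)$, and for any orientation it equals $\sum_i(-1)^i\dim\bH^i(M,\cP_M)$.
\end{thm-defi}

\begin{proof}
The stabilizers of closed points are connected, so all the characters $\epsilon$ are trivial. Thus $\nu$ does not depend on the weak orientation, and Theorem~\ref{index} applies.
\end{proof}

Now let $W\to C$ be a smooth projective family of Calabi-Yau threefolds over a connected smooth curve. Fix a relative polarization, or a family of stability conditions as in \cite{Sav23}, and let $\cM\to C$ be the relative moduli stack. By \cite[Section~7]{KLS24} and \cite{Sav23}, $\tM$ is proper over $C$ and the Kirwan blowups commute with passing to fibers. By \cite[Sections~4, 5]{KS21}, the relative virtual structure sheaf has Gysin restriction $t^!\cO^\vir_{\tM}=\cO^\vir_{\tM_t}$ for every $t\in C$.

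\begin{thm}\label{definv}
The integer $\mathrm{IDT}_\gamma(W_t)$ is independent of $t\in C$. In particular, so is the Euler characteristic of $\bH^*(M_t,\cP_{M_t})$.
\end{thm}

\begin{proof}
We first find a line bundle $\cK$ on $\cM^\red$ that restricts to a weak orientation on every fiber. If $\cM$ lies over finitely many points of $C$, apply Lemma~\ref{weak} to each of them. Otherwise, after replacing $C$ by a finite cover, there is an object of class $\gamma$ on the generic fiber of $W$. Extend it to a perfect complex $I_0$ on the smooth variety $W$. Its restriction to every fiber has Chern character $\gamma$, so the relative form of the determinant in Lemma~\ref{weak} gives $\cK$.

The direct image of $\cO^\vir_{\tM}\otimes\cK(\sum dE_d)$ is a class in $K_0(C)$. Gysin restriction commutes with twisting and with proper direct image. So $\mathrm{IDT}_\gamma(W_t)$ is the rank of this class for every $t$.
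\end{proof}

\begin{thebibliography}{BDIKP25}

\bibitem[Alp13]{Alp13} J.~Alper. Good moduli spaces for Artin stacks. \emph{Ann. Inst. Fourier}, 63(6):2349--2402, 2013.

\bibitem[BBBJ15]{BBBJ15} O.~Ben-Bassat, C.~Brav, V.~Bussi, and D.~Joyce. A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications. \emph{Geom. Topol.}, 19(3):1287--1359, 2015.

\bibitem[BBDJS15]{BBDJS15} C.~Brav, V.~Bussi, D.~Dupont, D.~Joyce, and B.~Szendr\H{o}i. Symmetries and stabilization for sheaves of vanishing cycles. \emph{J. Singul.}, 11:85--151, 2015.

\bibitem[BDIKP25]{BDIKP25} C.~Bu, B.~Davison, A.~Ib\'a\~nez N\'u\~nez, T.~Kinjo, and T.~P\u{a}durariu. Cohomology of symmetric stacks. arXiv:2502.04253.

\bibitem[Beh09]{Beh09} K.~Behrend. Donaldson-Thomas type invariants via microlocal geometry. \emph{Ann. of Math. (2)}, 170(3):1307--1338, 2009.

\bibitem[Des25]{Des25} P.~Descombes. Hyperbolic localization in Donaldson-Thomas theory. arXiv:2506.22400.

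\bibitem[DM20]{DM20} B.~Davison and S.~Meinhardt. Cohomological Donaldson-Thomas theory of a quiver with potential and quantum enveloping algebras. \emph{Invent. Math.}, 221:777--871, 2020.

\bibitem[Ful98]{Ful98} W.~Fulton. \emph{Intersection theory}. Springer, second edition, 1998.

\bibitem[HL14]{HL14} D.~Halpern-Leistner. On the structure of instability in moduli theory. arXiv:1411.0627.

\bibitem[HRS22]{HRS22} J.~Hekking, D.~Rydh, and M.~Savvas. Stabilizer reduction for derived stacks and applications to sheaf-theoretic invariants. arXiv:2209.15039.

\bibitem[Joy15]{Joy15} D.~Joyce. A classical model for derived critical loci. \emph{J. Differential Geom.}, 101(2):289--367, 2015.

\bibitem[JS12]{JS12} D.~Joyce and Y.~Song. A theory of generalized Donaldson-Thomas invariants. \emph{Mem. Amer. Math. Soc.}, 217(1020), 2012.

\bibitem[JU21]{JU21} D.~Joyce and M.~Upmeier. Orientation data for moduli spaces of coherent sheaves over Calabi-Yau 3-folds. \emph{Adv. Math.}, 381:107627, 2021.

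\bibitem[Kin24]{Kin24} T.~Kinjo. Decomposition theorem for good moduli morphisms. arXiv:2407.06160.

\bibitem[Kir85]{Kir85} F.~Kirwan. Partial desingularisations of quotients of nonsingular varieties and their Betti numbers. \emph{Ann. of Math. (2)}, 122(1):41--85, 1985.

\bibitem[Kir86]{Kir86} F.~Kirwan. Rational intersection cohomology of quotient varieties. \emph{Invent. Math.}, 86:471--505, 1986.

\bibitem[KL12]{KL12} Y.-H.~Kiem and J.~Li. Categorification of Donaldson-Thomas invariants via perverse sheaves. arXiv:1212.6444.

\bibitem[KLS24]{KLS24} Y.-H.~Kiem, J.~Li, and M.~Savvas. Generalized Donaldson-Thomas invariants via Kirwan blowups. \emph{J. Differential Geom.}, 127(3):1149--1205, 2024.

\bibitem[KS21]{KS21} Y.-H.~Kiem and M.~Savvas. K-theoretic generalized Donaldson-Thomas invariants. \emph{Int. Math. Res. Not. IMRN}, (24):19055--19090, 2021.

\bibitem[Lau83]{Lau83} G.~Laumon. Sur la cat\'egorie d\'eriv\'ee des $\mathcal D$-modules filtr\'es. In \emph{Algebraic geometry (Tokyo/Kyoto, 1982)}, Lecture Notes in Math. 1016, pages 151--237. Springer, 1983.

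\bibitem[Lun75]{Lun75} D.~Luna. Adh\'erences d'orbite et invariants. \emph{Invent. Math.}, 29:231--238, 1975.

\bibitem[Mas00]{Mas00} D.~B.~Massey. Critical points of functions on singular spaces. \emph{Topology Appl.}, 103:55--93, 2000.

\bibitem[MFK94]{MFK94} D.~Mumford, J.~Fogarty, and F.~Kirwan. \emph{Geometric invariant theory}. Springer, third edition, 1994.

\bibitem[MR19]{MR19} S.~Meinhardt and M.~Reineke. Donaldson-Thomas invariants versus intersection cohomology of quiver moduli. \emph{J. Reine Angew. Math.}, 754:143--178, 2019.

\bibitem[NO16]{NO16} N.~Nekrasov and A.~Okounkov. Membranes and sheaves. \emph{Algebr. Geom.}, 3(3):320--369, 2016.

\bibitem[Ric19]{Ric19} T.~Richarz. Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles. \emph{J. Algebraic Geom.}, 28:251--289, 2019.

\bibitem[Sai88]{Sai88} M.~Saito. Modules de Hodge polarisables. \emph{Publ. Res. Inst. Math. Sci.}, 24:849--995, 1988.

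\bibitem[Sai90]{Sai90} M.~Saito. Mixed Hodge modules. \emph{Publ. Res. Inst. Math. Sci.}, 26:221--333, 1990.

\bibitem[Sai00]{Sai00} M.~Saito. Mixed Hodge complexes on algebraic varieties. \emph{Math. Ann.}, 316:283--331, 2000.

\bibitem[Sav23]{Sav23} M.~Savvas. Intrinsic stabilizer reduction and generalized Donaldson-Thomas invariants. \emph{J. Inst. Math. Jussieu}, 22(4):1987--2025, 2023.

\bibitem[Tel00]{Tel00} C.~Teleman. The quantization conjecture revisited. \emph{Ann. of Math. (2)}, 152(1):1--43, 2000.

\bibitem[Tho00]{Tho00} R.~P.~Thomas. A holomorphic Casson invariant for Calabi-Yau 3-folds, and bundles on $K3$ fibrations. \emph{J. Differential Geom.}, 54(2):367--438, 2000.

\bibitem[Tub24]{Tub24} S.~Tubach. Mixed Hodge modules on stacks. arXiv preprint, 2024.

\end{thebibliography}

\end{document}
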